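\documentclass[a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\F}{{\mathbf F}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Zbar}{\overline{\Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CL}{\mathscr{L}}
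\newcommand{\CP}{\mathscr{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\an}{\mathrm{an}}

\title[Generic abelian varieties with everywhere good reduction]{Generic abelian varieties of every dimension with everywhere good reduction in one class field tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a number field $K$ with the following property. For every $g\ge 1$, some finite layer of the Hilbert $2$-class field tower of $K$ carries a principally polarised abelian variety of dimension $g$ with everywhere good reduction, whose $2$-adic Galois image is open in $\GSp_{2g}$. For large $g$ we obtain at least $2^{g/2-2}$ of them, pairwise non-isogenous over $\Qbar$. In particular, abelian varieties with trivial conductor and geometric endomorphism ring $\Z$ exist in all dimensions over fields of one and the same root discriminant.
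\end{abstract}

\maketitle

\section{\bf Introduction}
The starting point for the study of abelian schemes over rings of integers is a theorem of Fontaine~\cite{fon85}, found independently by Abrashkin.

\begin{thm}\label{thm:fontaine} Every nonzero abelian variety over $\Q$ has a prime of bad reduction.
\end{thm}

What makes the proof work is that $\Q$ has small root discriminant. Write $\delta_F$ for the root discriminant of a number field $F$. If $A/F$ has everywhere good reduction, then Fontaine bounds the root discriminant of $F(A[p])$ by $\delta_F\,p^{1+1/(p-1)}$, whatever the dimension of $A$. By this method, Schoof~\cite{sch03} extended Theorem~\ref{thm:fontaine} to several cyclotomic fields, and Brumer--Kramer~\cite{bk26} extended it, under GRH, to thousands of other fields. On the automorphic side, Chenevier's Hermite--Minkowski theorem~\cite{che20} predicts that a field of small root discriminant carries only finitely many simple abelian varieties with everywhere good reduction, in all dimensions together.

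In the other direction, Moret-Bailly's theorems on integral points~\cite{mob89, mob01} give abelian schemes of any dimension $g$ over the integers of a field which depends on $g$, and whose ramification is not controlled. Demb\'el\'e~\cite[Question 1.2]{dem22} asks which pairs $(F,g)$ occur. The surfaces found in~\cite{dk16, dem22} all have real multiplication, and he points to the endomorphism ring $\Z$ as the case that his methods do not reach. Let us call an abelian variety $A$ of dimension $g$ over a number field {\it generic} if the image of Galois on its $2$-adic Tate module is open in $\GSp_{2g}(\Q_2)$. This implies $\End_{\Qbar}(A)=\Z$. Since Fontaine's bound does not involve $g$, one is led to the following form of the existence problem.

\begin{quest}\rm\label{quest} How fast must $\delta_F$ grow with $g$, if $F$ is to carry a generic abelian variety of dimension $g$ with everywhere good reduction?
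\end{quest}

We show that it need not grow at all. In fact, no new ramification is needed as $g$ increases (Theorem~\ref{thm:main}).

\begin{theorem} There is a number field $K$ such that, for every $g\ge 1$, there is a finite everywhere unramified Galois $2$-extension $L/K$ with the following properties:
\begin{enumerate}[(i)]
\item there is a generic principally polarised abelian variety of dimension $g$ over $L$ with everywhere good reduction;
\item if $g$ is large enough, there are at least $2^{g/2-2}$ such varieties which are pairwise non-isogenous over $\Qbar$.
\end{enumerate}
\end{theorem}

The theorem is unconditional. By restriction of scalars, it yields a single totally real field over which the abelian varieties with everywhere good reduction have generic geometric factors of every dimension (Corollary~\ref{cor:main}).

The closest earlier work is that of Keller--Pagano~\cite{kp26} and Chenal~\cite{chl26}. They apply the Golod--Shafarevich theorem to construct arithmetic surfaces with infinite fundamental group, and Keller--Pagano deduce that the logarithm of the conductor of a curve over $\Q$ can grow linearly with its genus. Our construction begins with a tower of curves $Y_j\to Y$ of this kind, which degenerates totally at $2$ as in~\cite{chl26}. The Jacobians of the $Y_j$ are not simple, they have toric reduction at $2$, and their dimensions form a sparse set. Our varieties are instead Prym varieties of dihedral covers of degree $8$ of the $Y_j$. A dihedral cover of $Y$, chosen once, removes the toric part of the reduction at every level of the tower. We twist it by quadratic characters of $Y_j$ ramified along arbitrary subsets of a few fixed fibres, which changes the dimension in steps of one and introduces no new bad prime. We then prove that a single finite extension absorbs the ramification of all these covers, including the wild ramification at $2$. Finally, as all the covers have $2$-groups as monodromy, Serre's Frattini argument~\cite[\S 10.6]{ser89} shows that one choice of branch points makes all the Prym varieties generic.

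The field $K$ is very large and we do not make it explicit. So the theorem does not answer the question in~\cite{dem22} about real quadratic fields. We also do not know whether one can take $L=K$ for all $g$.

The paper is organised as follows. Section~\ref{sec:tower} constructs the tower, with the local properties that we need. Section~\ref{sec:local} contains two results on the reduction of Prym varieties, and Section~\ref{sec:mono} a monodromy computation. In Section~\ref{sec:branch} we choose the branch points, and in Section~\ref{sec:av} we prove the theorem.

\section{\bf A tower of curves over $\Q$}\label{sec:tower}

Curves are smooth, projective and geometrically connected. We view $\Qbar$ inside $\C$, write $G_k$ for the absolute Galois group of a field $k$, and use Berkovich analytic spaces. A rational base point on a punctured curve over $k$ gives an action of $G_k$ on its geometric fundamental group. The pointed cover attached to a $G_k$-stable open subgroup descends uniquely to $k$, together with its base point. If the subgroup is the kernel of a homomorphism fixed by $G_k$, the deck transformations are also defined over $k$. We always use these models.

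\begin{prop}\label{prop:tower} There are a curve $Y/\Q$ of genus $g_Y\ge 2$, a point $y_0\in Y(\Q)$, and pointed \'etale covers $X\to Y$ of degree $2$ and $Y_j\to Y$ of degree $2^j$, for $j\ge 0$, all defined over $\Q$, such that:
\begin{enumerate}[(a)]
\item the monodromy groups are $2$-groups, and $X_j:=X\times_Y Y_j$ is geometrically connected;
\item for every prime $p$, all these covers extend to finite \'etale covers of the stable model of $Y$ over $\Zbar_p$;
\item $Y_{\Q_2}^{\an}$ is a union of open sets, each isomorphic to an open subset of $\PP^{1,\an}_{\Q_2}$, over which all these covers are trivial.
\end{enumerate}
\end{prop}

\begin{proof} Let $n$ be a power of $2$, and $s$ the number of primes up to $17n$. We take $n$ so large that $16(s+1)<n$. Put
$$a_i=i,\qquad b_i=i+16n,\qquad B=\{a_i,b_i: 1\le i\le n\}.$$
Let $\Delta$ be the maximal pro-$2$ quotient of $\pi_1(\PP^1_{\Qbar}- B,\infty)$, a free pro-$2$ group of rank $2n-1$. The group $G_\Q$ acts trivially on the Frattini quotient of $\Delta$, so it acts on $\Delta$ through a pro-$2$ group. This action is unramified at the primes $p>17n$, since the points of $B\cup\{\infty\}$ are distinct modulo $p$ \cite[XIII]{sga1}. By Kummer theory, the image of $G_\Q$ is therefore generated by $s+1$ elements $\sigma_0,\ldots,\sigma_s$.

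We first construct a quotient of $\Delta$ by Harbater's patching method~\cite{har87} over $\Q_2$, where $|2|=1/2$. The discs $D_i=\{|x-a_i|<2/n\}$ are disjoint, and together with
$$W=\{x: |x-a_i|>1/(4n)\text{ for all } i\}$$
they cover $\PP^{1,\an}$. Let $\widetilde D_i\to D_i$ be the double cover
$$u^2=\frac{x-b_i}{x-a_i}=1-\frac{16n}{x-a_i}.$$
It is a connected open subset of the $u$-line. It splits over $D_i\cap W$, because $|16n/(x-a_i)|<|4|$ there. Let $H$ be the pro-$2$ group with generators $\tau_1,\ldots,\tau_n$ and relations $\tau_i^2=1$. For a finite quotient $Q$ of $H$, glue $Q\times W$ to the covers $(Q\times\widetilde D_i)/\langle\tau_i\rangle$ along these splittings. By rigid GAGA, we get a geometrically connected Galois cover of $\PP^1_{\Q_2}$ with group $Q$, unramified outside $B$ and split over $\infty$. These covers are compatible as $Q$ varies. After choosing $\Qbar\hookrightarrow\Qbar_2$, they give a surjection $\theta:\Delta\to H$ which sends the inertia groups at $a_i$ and $b_i$ to conjugates of $\langle\tau_i\rangle$.

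Next, let $p$ be odd. The stable model of the marked curve $(\PP^1,B)$ over $\Zbar_p$ has fewer than $2n$ nodes, and none if $p>17n$. We recall the structure of its tame covers~\cite{sai97}. Each node determines a procyclic subgroup $\langle z\rangle\subset\Delta$, up to conjugacy. The normalisation of the model in the cover attached to a finite quotient of $\Delta$ is semistable. The stabiliser of a point of its special fibre is conjugate to the image of $\langle z\rangle$ above a node, is an inertia group of the generic fibre above a marked point, and is trivial elsewhere.

Let $P$ be the quotient of $H$ by the relations
$$\theta(\sigma_l x)=\theta(x),\qquad \theta(z)^2=1,$$
where $0\le l\le s$, $x$ runs over a basis of $\Delta$, and $z$ runs over the elements attached to the nodes at all odd primes. Then $P$ has $n$ generators and at most $4ns+3n$ relations, all lying in the Frattini subgroup of the free group. Since $4ns+3n+1<n^2/4$, the Golod--Shafarevich theorem~\cite[Ch.~I, Appendix 2]{ser97} shows that $P$ is infinite, and stays infinite after imposing one more relation of the form $\tau^2=1$. The map $\Delta\to P$ is fixed by $G_\Q$. So the pointed covers attached to open subgroups of $P$ are defined over $\Q$. Over $\Q_2$, the Galois ones are the patched covers, by uniqueness of descent.

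Choose an open normal subgroup $P_0$ of $P$, contained in the Frattini subgroup, which meets the images of the finitely many groups $\langle z\rangle$ trivially. Let $(Y,y_0)$ be the corresponding pointed cover. It dominates the double cover branched along $B$, so $g_Y\ge2$. Choose an open subgroup $P'$ of index $2$ in $P_0$, and $\tau\in P_0- P'$. The closed subgroup generated by $\tau$ has infinite index, by the previous paragraph. So there are open subgroups $P_j\subset P_0$ of index $2^j$ containing $\tau$. Let $X$ and $Y_j$ correspond to $P'$ and $P_j$. They are \'etale over $Y$ because $\tau_i\notin P_0$, and (a) holds because $P_j\not\subset P'$.

Let $N\subset P_0$ be open and normal in $P$. In the cover attached to $N$, the group $P_0/N$ freely permutes the copies of $W$ and of $\widetilde D_i$. This gives (c). For odd $p$, it acts freely on the special fibre of the normalised model, which gives (b). For $p=2$, our covers are topological coverings of $Y^{\an}_{\C_2}$ by (c). They therefore come from coverings of the dual graph of the stable reduction, and (b) follows.
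\end{proof}

\begin{rem}\rm\label{rem:descent} If $Y$ has a semistable model $\mathcal Y$ over the integers of a finite extension $k/\Q_p$, then the covers extend to finite \'etale covers of $\mathcal Y$ itself. Indeed, $\mathcal Y$ dominates the stable model, and its finite \'etale covers over $\CO_{k^{\mathrm{nr}}}$ and over $\Zbar_p$ both correspond to those of its geometric special fibre. The claim then follows from (b) and the uniqueness of pointed descent.
\end{rem}

\section{\bf Reduction of Prym varieties}\label{sec:local}

\subsection{Potentially good reduction} Let $C$ be a curve over $\C_p$, and $R\subset C(\C_p)$ a non-empty finite set. A semistable model on which the points of $R$ specialise to distinct smooth points defines a {\it skeleton} $\Sigma\subset C^{\an}$ of $(C,R)$. It is a graph with a vertex for each component, an edge for each node, and a leg ending at each point of $R$. Its complement is a disjoint union of open discs. For a nonzero rational function $\xi$, the function $\log|\xi|$ is piecewise linear on $\Sigma$, with integer slopes. We refer to~\cite{bpr13} for these facts.

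The following lemma is in the spirit of Raynaud's theorem on $p$-group covers~\cite{ray90}. It holds for all $p$, including $p=2$.

\begin{lem}\label{lem:good} Let $Z\to C$ be a connected cover $w^4=\xi$ with branch set $R$. Suppose that $(C,R)$ has a skeleton $\Sigma$ along which no slope of $\log|\xi|$ is divisible by $4$. Then the Prym variety of the involution $\sigma: w\mapsto -w$ of $Z$ has good reduction.
\end{lem}

\begin{proof} The toric rank of the Prym variety is the dimension of the $(-1)$-eigenspace of $\sigma$ on $H_1(Z^{\an},\Q)$. So it suffices to show that $\sigma$ fixes every embedded circle of $Z^{\an}$ pointwise. No such circle meets an open disc. Hence it is enough to show that every point $z$ with $\sigma z\ne z$ lies in an open disc of $Z^{\an}$.

The stabiliser of $z$ in $\mu_4$ is trivial, so the cover splits in a neighbourhood of the image $x$ of $z$. By the assumption on slopes, $x\notin\Sigma$. Thus $x$ lies in an open disc disjoint from $\Sigma$. Move slightly from $x$ towards $\Sigma$, to a point $x'$ of type $2$ where the cover still splits. Then $x'$ is the Gauss point of a closed disc $D=\{|t|\le1\}$ disjoint from $\Sigma$, and we may assume that $|t(x)|<1$. Over $D$ the cover is given by $w^4=u$, with $u\in\CO(D)^\times$ and $u(0)=1$. Moreover $u=v^4$ for some $v$ in the completed residue field $\mathscr H(x')$.

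We now use Dwork's transfer argument. The operators $\frac1{l!}(d/dt)^l$ have norm at most $1$ on $\mathscr H(x')$. Since $v'/v=u'/(4u)$, the elements $c_l=v^{(l)}/(l!\,v)$ lie in $\CO(D)$, and so $|c_l(0)|\le |c_l(x')|\le 1$. Therefore the formal fourth root $\sum_l c_l(0)t^l$ of $u$ converges for $|t|<1$. The cover is trivial over this open disc, which contains $x$.
\end{proof}

\subsection{A uniform field of semistable reduction} For a finite extension $k/\Q_p$, we put $k^\flat=k$ if $p=2$, and $k^\flat=k^{\mathrm{nr}}$ if $p$ is odd.

\begin{lem}\label{lem:uniform} Let $k_0/\Q_p$ be finite, let $R\subset Y(k_0)$ be finite, and let $R_j$ be its preimage in $Y_j$. There are finite extensions $k_0(\sqrt{-1})\subset k\subset k'$ such that, for all $j$:
\begin{enumerate}[(i)]
\item $G_{k^\flat}$ acts trivially on $H^1((Y_j- R_j)_{\Qbar_p},\Z/2\Z)$;
\item if $Z\to X_j$ is a geometrically connected cover $w^4=\xi$, with $\xi\in k^\flat(X_j)$, which is branched only above $R$, then $\Jac(Z)$ is semistable over $k'k^\flat$.
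\end{enumerate}
\end{lem}

\begin{proof} We enlarge $k_0$ so that it contains $\sqrt{-1}$, and so that $Y$ has a semistable model over $\CO_{k_0}$ on which $R\cup\{y_0\}$ specialises to distinct smooth points, with trivial Galois action on the dual graph. By Remark~\ref{rem:descent}, the curves $Y_j$ and $X_j$ have semistable models which are finite \'etale over this one.

\smallskip
{\it The case where $p$ is odd.} The points of $R_j$ are rational over $k_0^{\mathrm{nr}}$. So every element $\sigma$ of inertia satisfies $(\sigma-1)^3=0$ on $H^1((Y_j- R_j)_{\Qbar_p},\Z_2)$, by~\cite[IX]{sga7}. Inertia thus acts through its quotient $\Z_2(1)$, and $\sigma^4\equiv1 \bmod 2$. Hence (i) holds for any totally ramified extension $k/k_0$ of degree $4$.

Let $\varpi$ be a uniformiser of $k$, and $k'=k(\varpi^{1/4})$. Consider the completed local rings of the model of $X_j$ over $k^{\mathrm{nr}}$. Their units are fourth powers. By Weierstrass preparation, $\xi$ is a fourth power times $\varpi^a$ at an unmarked smooth point, and a fourth power times $\varpi^ax^l$ at a marked point $x=0$ or at a node $xy=\varpi^e$. Over $k'k^{\mathrm{nr}}$, where $\varpi$ is a fourth power, the normalisation in $Z$ is thus locally a disjoint union of pieces obtained by extracting an $r$-th root of $x$ (and of $y$, at a node), with $r\mid 4$. These are smooth or nodal, which proves (ii).

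\smallskip
{\it The case $p=2$.} By Proposition~\ref{prop:tower}(c), the points of $R_j$ are $k_0$-rational, and the components of the reduction of $Y_j$ have genus $0$. Galois acts on the dual graph of $Y_j$ by deck transformations which fix the vertex carrying the base point, hence trivially. So $J=\Jac(Y_j)$ is the quotient of a split torus by a lattice of $k_0$-points. It follows that all halves of all points of $J(k_0)$ are rational over the finite extension $k=k_0(\sqrt{k_0^\times})$. A class in $H^1((Y_j- R_j)_{\Qbar_2},\Z/2\Z)$ is determined by a subset $T\subset R_j$ of even cardinality and a square root of $\CO(T)$ in the Picard group. As $Y_j$ has a rational point, (i) follows.

To prove (ii), we may allow $\xi$ to have coefficients in a fixed finite extension of $k$, which we still call $k$. By Proposition~\ref{prop:tower}(c) and compactness, we can then cover $Y_k^{\an}$ by finitely many affinoids $U_\alpha$ with the following property. Each $U_\alpha$ lies in the interior of an affinoid $U'_\alpha$ over which all the $X_j$ are trivial, and which is a closed disc with coordinate $t$ minus finitely many open discs. We may assume that $U'_\alpha(k)\neq\emptyset$, that the centres $d_l$ of the removed discs lie in $k$, and that all radii lie in $|k^\times|$.

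Consider $\xi$ on one of the copies of $U'_\alpha$ in $X_j$. The ring $\CO(U'_\alpha)$ is principal. By the description of its units~\cite[Ch.~2]{fvp04}, $\xi$ is the fourth power of a meromorphic function times
$$\lambda\prod_{y\in R\cap U'_\alpha}(t-t(y))^{e_y}\prod_l(t-d_l)^{m_l}\cdot(1+\varepsilon),$$
where $\lambda\in k^\times$, $0\le e_y,m_l\le3$, and $\varepsilon\in\CO(U'_\alpha)$ has norm less than $1$. The group $k^\times/k^{\times4}$ is finite. The restriction $\CO(U'_\alpha)\to\CO(U_\alpha)$ is completely continuous and $k$ is locally compact, so the possible $\varepsilon$ form a relatively compact subset of $\CO(U_\alpha)$. Moreover $1+\varepsilon$ and $1+\varepsilon'$ differ by a fourth power on $U_\alpha$ as soon as $\|\varepsilon-\varepsilon'\|_{U_\alpha}<|8|$. So the restriction of $Z$ to a copy of $U_\alpha$ belongs to a finite list of covers of $U_\alpha$, {\it independent of $j$ and $\xi$}.

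Let $\ell\in\{3,5\}$, and let $Z_\alpha$ be the preimage of $U_\alpha$ in $Z^{\an}$. There is a $G_k$-equivariant spectral sequence
$$E_1^{a,b}=\bigoplus_{\alpha_0<\cdots<\alpha_a}H^b\big((Z_{\alpha_0}\cap\cdots\cap Z_{\alpha_a})_{\C_2},\F_\ell\big)\ \Longrightarrow\ H^{a+b}(Z_{\Qbar_2},\F_\ell),$$
and the \'etale cohomology groups on the left are finite discrete Galois modules; see~\cite[\S\S 3.7, 6.1]{hub96} for the comparison and finiteness theorems. Each intersection is a disjoint union of smooth affinoids from a fixed finite list. So there is a finite extension $k'/k$, independent of $j$ and $\xi$, such that $G_{k'}$ acts trivially on $E_1$ for both values of $\ell$. Then $G_{k'}$ acts unipotently on $H^1(Z_{\Qbar_2},\F_\ell)$, and through a pro-$\ell$ group on $T_\ell\Jac(Z)$. The elements of the inertia group of $k'$ which act unipotently on $T_\ell\Jac(Z)$ form an open normal subgroup that does not depend on $\ell$~\cite[IX, \S 4]{sga7}. Its index is a power of $3$ and a power of $5$, hence is $1$. This proves (ii).
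\end{proof}

\section{\bf Monodromy of dihedral covers}\label{sec:mono}

Let $D_4\subset\GL_2(\Q)$ be the symmetry group of the square. It has order $8$, and is orthogonal and absolutely irreducible. Let $C$ be a compact Riemann surface, and $\CL$ a rank $2$ local system with monodromy group $D_4$ on the complement of finitely many {\it singular} points. We also write $\CL$ for its direct image on $C$. Poincar\'e duality makes $V=H^1(C,\CL)$ a symplectic space.

By an {\it arc} we mean an embedded path which joins two points with local monodromy $-1$, and meets no other singular point. For an arc $\gamma$, let $E_\gamma$ be the Euclidean plane of sections of $\CL$ along its interior. The stalks of $\CL$ at the endpoints vanish, so restriction gives a map
$$r_\gamma:V\to H^1(\gamma,\CL)\simeq E_\gamma.$$
Let $\delta_\gamma:E_\gamma\to V$ be its adjoint. Near an arc, or near two arcs meeting only at one endpoint, $\CL$ is the sum of two copies of the sign local system of a double cover of a disc. The Picard--Lefschetz formulas for such a double cover give the following:
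\begin{itemize}
\item $r_\gamma\delta_\gamma=0$;
\item if $\gamma$ and $\gamma'$ meet only at one common endpoint, then $r_{\gamma'}\delta_\gamma$ is a nonzero multiple of the parallel transport $E_\gamma\to E_{\gamma'}$ near that point;
\item moving one endpoint of $\gamma$ along $\gamma$, once around the other endpoint, and back, acts on $V$ by $1+N_\gamma$, where $N_\gamma$ is a nonzero multiple of $\delta_\gamma r_\gamma$.
\end{itemize}
In particular $N_\gamma\in\mathfrak{sp}(V)$ and $N_\gamma^2=0$. Also $N_\gamma\ne0$ if there is a third point with local monodromy $-1$.

\begin{prop}\label{prop:mono} Let $p_1,\ldots,p_4$ be distinct points with local monodromy $-1$. Then the $N_\gamma$, for the arcs $\gamma$ joining two of the $p_i$, generate the Lie algebra $\mathfrak{sp}(V)$.
\end{prop}

\begin{proof} We extend scalars to $\C$, and let $\g$ be the Lie algebra that they generate.

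Cut $C$ along simple loops based at $p_1$, and otherwise disjoint, into a polygon whose only interior singular point is $p_3$, and one monogon around each remaining singular point. Join the corners of the polygon to $p_3$ by arcs $\gamma_1,\ldots,\gamma_r$, and erase the loops. Each face of the resulting graph is an open disc with at most one singular point, and has both $p_1$ and $p_3$ on its boundary. Add an arc $\alpha$ from $p_1$ to $p_2$, and an arc $\beta$ from $p_3$ to $p_4$, inside the faces containing $p_2$ and $p_4$. The faces are still discs with at most one singular point, so $H^1_c(-,\CL)$ vanishes on them. Hence the maps $r_\gamma$, for $\gamma\in\{\alpha,\beta,\gamma_1,\ldots,\gamma_r\}$, have no common kernel. Dually, the images of the $\delta_\gamma$ span $V$.

We first show that $V$ is a simple $\g$-module. Let $U$ be a submodule, and put $U_\gamma=r_\gamma(U)$. Then $\delta_\gamma(U_\gamma)\subset U$. So, if $\gamma$ and $\gamma'$ meet only at one endpoint, parallel transport near that point identifies $U_\gamma$ with $U_{\gamma'}$. It follows that transport along each $\gamma_i$ carries $U_\alpha$ to $U_\beta$. The monodromy group is generated by $-1$ and the transports along the loops $\gamma_i^{-1}\gamma_{i'}$, so it preserves $U_\alpha$. Thus either all the $U_\gamma$ vanish and $U=0$, or $U_\gamma=E_\gamma$ for all edges $\gamma$ and $U=V$.

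Next we show that $\g$ contains an element of rank one. Let $W_+$ and $W_-$ be the images of $\delta_\alpha$ and $\delta_{\gamma_1}$. They are isotropic planes in duality. A suitable multiple of $[N_\alpha,N_{\gamma_1}]$ acts by $\pm1$ on $W_\pm$, and by $0$ on $(W_+\oplus W_-)^\perp$. It defines a grading $\g=\bigoplus\g_i$. By the Poincar\'e--Birkhoff--Witt theorem, the $\g$-module generated by a $\g_0$-stable subspace $W'\subset W_+$ meets $W_+$ in $W'$. So $W_+$ is a simple $\g_0$-module. As $\dim W_+=2$, the image of $\g_0$ in $\mathfrak{gl}(W_+)$ contains $\mathfrak{sl}(W_+)$. Under $\mathfrak{sp}(V)=\Sym^2V$, the space $\g_2$ is a $\g_0$-submodule of $\Sym^2W_+$ containing $N_\alpha\neq 0$. Hence $\g_2=\Sym^2W_+$, which contains elements of rank one.

The elements of rank one span an ideal $\mathfrak h$ of $\g$. Since $\g$ is reductive and $V$ is simple, $V$ is isotypic under $\mathfrak h$. The presence of an element of rank one forces it to be simple. By~\cite[Lemme 5.11]{del74}, an irreducible subalgebra of $\mathfrak{sp}(V)$ generated by elements of rank one is equal to $\mathfrak{sp}(V)$.
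\end{proof}

\section{\bf The choice of the branch points}\label{sec:branch}

\subsection{Integral points with full monodromy} The next lemma combines Moret-Bailly's theorem with the Frattini argument.

\begin{lem}\label{lem:special} Let $S$ be a finite set of primes containing $2$. Let $\CP$ be a smooth separated scheme of finite type over $\Z[1/S]$ with non-empty geometrically irreducible fibres, and $\Gamma$ a quotient of $\pi_1(\CP)$ which has an open pro-$2$ subgroup. For $p\in S$, let $k_p/\Q_p$ be finite Galois, and $\Omega_p\subset\CP(k_p)$ non-empty, open and Galois stable. Then there are a number field $K_1$ and a point $x\in\CP(\CO_{K_1}[1/S])$ such that:
\begin{enumerate}[(i)]
\item for $p\in S$, every embedding $K_1\hookrightarrow\Qbar_p$ sends $x$ into $\Omega_p$;
\item the map $G_{K_1}\to\Gamma$ induced by $x$ is surjective.
\end{enumerate}
\end{lem}

\begin{proof} Without (ii), this is~\cite[Th\'eor\`eme 1.3]{mob89}, which applies because we impose no condition at infinity. Let $\Gamma_0\subset\Gamma$ be an open normal pro-$2$ subgroup, and $\CP_0\to\CP$ the corresponding cover. The group $H^1(\CP_0,\Z/2\Z)$ is finite, since $\CP_0$ is of finite type over $\Z[1/2]$. So the Frattini subgroup $\Phi$ of $\Gamma_0$ is open. A closed subgroup of $\Gamma$ which surjects onto $\Gamma/\Phi$ contains $\Gamma_0$, and is therefore equal to $\Gamma$.

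By the Chebotarev theorem for schemes~\cite{ser65}, each conjugacy class of $\Gamma/\Phi$ is the Frobenius class of a point of $\CP(\F_q)$, for infinitely many primes $q$. Choose one such point for each class, with distinct primes $q\notin S$. Let $\Omega_q\subset\CP(\Z_q)$ be its residue class, and apply Moret-Bailly's theorem with these primes added to $S$. The resulting point is still integral at each $q$. The image of $G_{K_1}$ meets every conjugacy class of the finite group $\Gamma/\Phi$, so it is the whole group.
\end{proof}

\subsection{The parameter space} Let $\pi:X\to Y$ be as in Proposition~\ref{prop:tower}, with involution $\iota$. Fix a finite set $S$ of primes, containing $2$, such that $\pi$ extends to an \'etale cover of smooth proper curves over $\Z[1/S]$. For an integer $m\ge3$, put
$$b=\deg\omega_X^{\otimes m},\qquad c=2g_Y-2+b,\qquad M=6c+4.$$
Let $\CP$ be the $\Z[1/S]$-scheme of tuples $(f,t_1,\ldots,t_M)$, with $f$ a nonzero section of $\omega_X^{\otimes m}$ and $t_i\in Y$, such that the divisor
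$$R=R_0+t_1+\cdots+t_M,\qquad\text{where } R_0=\pi_*\dv(f),$$
is \'etale and disjoint from $y_0$. It is open in the product of a vector bundle with $Y^M$. To such a tuple we attach the function
$$h=f/\iota^*f$$
on $X$. It satisfies $\iota^*h=1/h$, its zeros and poles are simple, and they form the set $\pi^{-1}(R_0)$. We call a point of $\CP(\Qbar_p)$ {\it odd} if $(X,\pi^{-1}R)$ has a skeleton on every edge of which $\log|h|$ has odd slope.

\begin{lem}\label{lem:odd} For $m$ large enough, the fibres of $\CP$ are non-empty, and for each $p\in S$ there are a finite Galois extension $k_p/\Q_p$ and a non-empty open Galois stable set $\Omega_p\subset\CP(k_p)$ of odd points.
\end{lem}

\begin{proof} Let $p\in S$, and let $\mathcal X$ be the stable model of $X$ over a large finite Galois extension $k_p/\Q_p$. By Proposition~\ref{prop:tower}(b), $\iota$ acts freely on its special fibre. Select one node in each $\iota$-orbit of nodes. Since $\omega$ is ample, for large $m$ there is a section $\bar f$ of $\omega^{\otimes m}$ on the geometric special fibre such that:
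\begin{itemize}
\item $\bar f$ vanishes to order exactly one on both branches of each selected node, and does not vanish at the other nodes;
\item its other zeros are simple, and no two of them are exchanged by $\iota$.
\end{itemize}
Indeed, among the sections vanishing at the selected nodes, the first condition is open and non-empty. Vanishing on $2x$ or on $x+\iota x$, for a smooth point $x$, has codimension $2$, while $x$ varies in dimension $1$. The same count shows that the fibres of $\CP$ are non-empty.

Enlarge $k_p$ and lift $\bar f$ to a section $f$ on $\mathcal X$. At a selected node, write the completed local ring as $\CO_{k_p}[[x,y]]/(xy-\varpi^2)$, for some $\varpi\neq0$ in the maximal ideal. In a local trivialisation,
$$f=c_0+\sum_{i\ge1}(\alpha_ix^i+\beta_iy^i),\qquad |c_0|<1,\quad|\alpha_1|=|\beta_1|=1.$$
For large $m$, the linear map which sends a section to its constant terms at the selected nodes is surjective, as this is true on the special fibre. So, without changing $\bar f$, we can arrange that $c_0=u\varpi$ at each selected node, where $u=1$ if $p=2$ and $u=0$ otherwise.

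Along the corresponding edge we then have $|f|=\max(|x|,|y|)$, while $\iota^*f$ is a unit. So $\log|h|$ has slope $\pm1$ on both halves of this edge, and likewise on its image under $\iota$. At the midpoint, put $x=\varpi z$. Then $f/\varpi$ reduces to $\bar\alpha_1z+u+\bar\beta_1/z$, which has two distinct zeros. Hence the zeros and poles of $h$ specialise to distinct smooth points of the model obtained by subdividing each edge at its midpoint. Choose the $t_i$ so that their preimages specialise to further distinct smooth points. We can also avoid $y_0$, after a small perturbation of the tuple. This gives an odd point. The reductions and slopes above do not change under small perturbations, and Galois conjugates of odd points are odd. The lemma follows.
\end{proof}

\section{\bf The abelian varieties}\label{sec:av}

\subsection{The construction} Fix $m$ as in Lemma~\ref{lem:odd}. The curves $Y- R$, with base point $y_0$, form a family over $\CP$. Since $2\in S$, the group $\pi_1(\CP)$ acts on the maximal pro-$2$ quotient $\Pi$ of the fundamental group of a geometric fibre~\cite[XIII, \S 4]{sga1}. Its image $\Gamma$ has an open pro-$2$ subgroup, because $\Pi$ is finitely generated. We apply Lemma~\ref{lem:special} to $\Gamma$ and the sets $\Omega_p$ of Lemma~\ref{lem:odd}. This gives a point $(f,t_1,\ldots,t_M)$ over a number field $K_1$, {\it which stays fixed from now on}. We identify $\Pi$ with the group of its fibre.

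The cover $w^4=h$ of $X_{\Qbar}$ is Galois over $Y_{\Qbar}$. Its group is generated by $w\mapsto\sqrt{-1}\,w$ and by the lift $w\mapsto1/w$ of $\iota$. So it defines a surjection $\rho_0:\Pi\to D_4$, under which $X$ corresponds to the subgroup of rotations. The local monodromy has order $4$ at the points of $R_0$, and is trivial elsewhere. We enlarge $K_1$ so that the points of $R$ are rational, and so that $G_{K_1}$ fixes $\rho_0$ and acts on $\Pi$ through a pro-$2$ group. This action is unramified outside $S$, and its image is open in $\Gamma$.

Let $\Pi_j\subset\Pi$ be the subgroup attached to $Y_j$. Let $T\subset Y_j(\Qbar)$ be any set of points above $t_1,\ldots,t_M$ which contains exactly one point $p_i$ above $t_i$ for $i=1,\ldots,4$. Choose a character $\psi:\Pi_j\to\{\pm1\}$ which is ramified exactly at $T$ if $\#T$ is even, and exactly at $T$ and one point above $R_0$ if $\#T$ is odd. Put
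$$\rho=\psi\cdot\rho_0|_{\Pi_j}:\Pi_j\to D_4.$$
Its local monodromy has order $4$ at the $2^jb$ points above $R_0$, is $-1$ at the points of $T$, and is trivial elsewhere. Its image also contains a reflection, because $X_j$ is connected. So $\rho$ is surjective. Let $Z\to Y_j$ be the corresponding cover, and $\CL$ the corresponding local system. Over $X_j$, the cover $Z$ has an equation
\begin{equation}\label{eq:Z} w^4=h\varphi^2,\end{equation}
where $\varphi\in\Qbar(Y_j)$ is a Kummer generator for $\psi$.

Fix a reflection $\kappa\in D_4$. We define $A_T$ to be the Prym variety of the double cover
$$Z/\langle\kappa\rangle\longrightarrow Z/\langle\kappa,-1\rangle.$$
Then $H^1(A_T,\Q)$ is the part of $H^1(Z,\Q)$ on which $\kappa$ acts by $1$ and $-1$ acts by $-1$. This is isomorphic to $V=H^1(Y_j(\C),\CL)$. The stalks of $\CL$ vanish at the singular points, and $H^0=H^2=0$. So the Euler characteristic formula gives $\dim V=2\big(2^j(2g_Y-2)+2^jb+\#T\big)$, that is,
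\begin{equation}\label{eq:dim}\dim A_T=2^jc+\#T.\end{equation}

\subsection{The field of definition} For each of the finitely many embeddings $K_1\hookrightarrow\Qbar_p$ with $p\in S$, apply Lemma~\ref{lem:uniform} to the completion $k_0$ of $K_1$ and to $R$. Let $K\supset K_1$ be a totally complex Galois number field whose completions contain all the resulting fields $k'$. Let $L_j$ be the extension of $K$ cut out by the action of $G_K$ on $\Hom(\Pi_j,\{\pm1\})$. It is a finite Galois $2$-extension. The group $G_{L_j}$ fixes $\rho$, so $Z$ and $A_T$ are defined over $L_j$.

\begin{prop}\label{prop:egr} The extension $L_j/K$ is everywhere unramified, and $A_T$ has everywhere good reduction over $L_j$. Moreover, $A_T$ is isogenous over $L_j$ to a principally polarised abelian variety.
\end{prop}

\begin{proof} The Tate module $T_2\Jac(Z)$ is a quotient of $(\ker\rho)^{\mathrm{ab}}$, and the action on $\Pi$ is unramified outside $S$. With the N\'eron--Ogg--Shafarevich criterion, this proves the first two assertions away from $S$.

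Let $p\in S$, and fix any embedding $\Qbar\hookrightarrow\Qbar_p$. The inertia group of $K$ lies in $G_{k^\flat}$, so $L_j/K$ is unramified there by Lemma~\ref{lem:uniform}(i). The same statement shows that $G_{k^\flat}$ fixes $\rho$. By Kummer theory, $Z\to X_j$ is then a cover as in Lemma~\ref{lem:uniform}(ii). Hence $A_T$ is semistable over an unramified extension of the completion of $L_j$, and so over this completion itself.

It remains to see that the reduction is potentially good. Our point of $\CP$ is odd; let $\Sigma$ be a skeleton of $(X,\pi^{-1}R)$ as in the definition. By Proposition~\ref{prop:tower}(b), its preimage in $X_j^{\an}$ is a skeleton whose edges and legs map isometrically onto those of $\Sigma$. Erase the legs ending at points where $Z$ is unramified. The slopes of $\log|h\varphi^2|$ are odd on the edges and on the legs above $R_0$, since those of $\log|h|$ are. On a leg above $T$, the function $|h|$ is constant, and $\varphi$ has exactly one zero or pole of odd order in the residue disc. So the slopes there are congruent to $2$ modulo $4$. By~\eqref{eq:Z} and Lemma~\ref{lem:good}, the Prym variety of $Z\to Z/\langle-1\rangle$ has potentially good reduction. So does its isogeny factor $A_T$.

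Finally, as the Prym variety of a double cover, $A_T$ has a polarisation over $L_j$ whose degree is a power of $2$. Galois acts on its kernel through a $2$-group. So this kernel, if nonzero, contains a rational point of order $2$. Such a point generates an isotropic subgroup, and the polarisation descends to the quotient~\cite[\S 23]{mum70}. Repeating this gives a principal polarisation.
\end{proof}

\begin{prop}\label{prop:generic} The variety $A_T$ is generic. If $T\ne T'$ are two sets as above in $Y_j$, with the same points $p_1,\ldots,p_4$, then $A_T$ and $A_{T'}$ are not isogenous over $\Qbar$.
\end{prop}

\begin{proof} Let $1\le i\le4$. Let $\gamma$ be an embedded path in $Y_j(\C)$ from $p_i$ to a point $q$ above some $t_{i'}$, with $i'\ne i$, whose interior avoids the points above $R\cup\{y_0\}$. Move $p_i$ along $\gamma$, once around $q$, and back. Projecting to $Y$, we get a loop in $\CP(\C)$ in which only $t_i$ moves. Let $\mu_\gamma\in\Gamma$ be its image.

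The other points of $Y_j$ above $t_i$ also move during this loop, but $Z$ is not branched at them. So $\mu_\gamma$ acts on $V$ as the motion of $p_i$ alone. That is, it acts by $1+N_\gamma$ if $q\in T$, and trivially if $q\notin T$.

The image of any open subgroup of $G_{L_j}$ is open in $\Gamma$, so it contains a positive power of $\mu_\gamma$. Hence the Lie algebra of the Galois image on $H^1(A_T,\Q_2)=V\otimes\Q_2$ contains $N_\gamma$ for every arc joining two of the $p_i$. By Proposition~\ref{prop:mono}, it contains $\mathfrak{sp}(V)\otimes\Q_2$. As the cyclotomic character has infinite image, $A_T$ is generic.

For the second assertion, we may suppose that there is a point $q\in T- T'$. Take $\gamma$ from $p_1$ to $q$. Then $\mu_\gamma$ has infinite order on $H^1(A_T,\Q_2)$, and acts trivially on $H^1(A_{T'},\Q_2)$. So these two spaces are not isomorphic under any open subgroup of $G_{L_j}$.
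\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main} There is a number field $K$ such that, for every $g\ge1$, some finite everywhere unramified Galois $2$-extension $L/K$ carries a generic principally polarised abelian variety of dimension $g$ with everywhere good reduction. For $g\ge2c+4$, it carries at least $2^{g/2-2}$ of them which are pairwise non-isogenous over $\Qbar$.
\end{thm}

\begin{proof} Let $g\ge2c+4$. Choose $d=2^j$ with $2dc\le g-4<4dc$, and put $e=g-4-dc$. Then $(g-4)/2\le e<3dc$. Fix $p_1,\ldots,p_4$, and let $T$ consist of these and of any $e$ of the $6dc$ points of $Y_j$ above $t_5,\ldots,t_M$. By~\eqref{eq:dim}, we have $\dim A_T=g$. The number of choices is
$$\binom{6dc}{e}\ge2^e\ge2^{g/2-2}.$$
We conclude by Propositions~\ref{prop:egr} and~\ref{prop:generic}, with $L=L_j$.

Finitely many values of $g$ remain, and we are free to enlarge $K$. So it suffices to find, for each of them, one example over some number field. Consider the Jacobians of the curves $y^2=\prod_{i=1}^{2g+2}(x-u_i)$ over the space of distinct $u_i$ over $\Z[1/2]$. Their topological monodromy has finite index in $\Sp_{2g}(\Z)$~\cite{aca79}. The Jacobian of $y^2=x^{2g+2}-1$ has complex multiplication, so it has good reduction and rational $3$-torsion over some finite Galois extension $k_2/\Q_2$. The same holds for nearby $k_2$-points of the family, because the integral points of the fine moduli scheme with level $3$ structure are open among its $k_2$-points. Now Lemma~\ref{lem:special}, with $S=\{2\}$ and $\Gamma$ the $2$-adic monodromy group, gives a generic Jacobian with potentially good reduction everywhere. It has everywhere good reduction over a finite extension.
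\end{proof}

\begin{cor}\label{cor:main}
\begin{enumerate}[(a)]
\item There is a constant $\delta$ such that, for every $g\ge1$, some number field of root discriminant $\delta$ carries an abelian variety $A$ of dimension $g$ with everywhere good reduction and $\End_{\Qbar}(A)=\Z$.
\item There is a totally real field $F$ such that, for every $g\ge1$, some nonzero abelian variety over $F$ with everywhere good reduction is, over $\Qbar$, a product of generic abelian varieties of dimension $g$.
\end{enumerate}
\end{cor}

\begin{proof} Part (a) holds with $\delta=\delta_K$. For (b), recall that $K$ may be taken Galois over $\Q$. By weak approximation and Krasner's lemma, there is a totally real field $F$ with $F\otimes\Q_p\simeq K\otimes\Q_p$ for all $p$ ramified in $K$. Then $FL/F$ is unramified at all finite places. So the Weil restriction to $\CO_F$ of an abelian scheme over $\CO_{FL}$ is an abelian scheme. We apply this to the varieties of Theorem~\ref{thm:main}.
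\end{proof}

\begin{rem}\rm The extension $L_j/K$ is needed only to define the character $\psi$, that is, its branch divisor and a square root of the class of that divisor. To take $L=K$ by our method, one would need $K$-rational characters $\psi$ with any prescribed number of branch points in the fixed fibres. We have no way of producing them.
\end{rem}

\begin{thebibliography}{99}

\bibitem{aca79} N.~A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979), 318--327.

\bibitem{bpr13} M.~Baker, S.~Payne and J.~Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. \textbf{605} (2013), 93--121.

\bibitem{bk26} A.~Brumer and K.~Kramer, \emph{Fields with no everywhere good abelian varieties}, arXiv:2603.17708.

\bibitem{chl26} P.~Chenal, \emph{A proper arithmetic surface with infinite \'etale fundamental group}, arXiv:2610.05972.

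\bibitem{che20} G.~Chenevier, \emph{An automorphic generalization of the Hermite--Minkowski theorem}, Duke Math. J. \textbf{169} (2020), 1039--1075.

\bibitem{del74} P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974), 273--307.

\bibitem{dem22} L.~Demb\'el\'e, \emph{On the existence of abelian surfaces with everywhere good reduction}, Math. Comp. \textbf{91} (2022), 1381--1403; arXiv:1903.10394.

\bibitem{dk16} L.~Demb\'el\'e and A.~Kumar, \emph{Examples of abelian surfaces with everywhere good reduction}, Math. Ann. \textbf{364} (2016), 1365--1392.

\bibitem{fon85} J.-M.~Fontaine, \emph{Il n'y a pas de vari\'et\'e ab\'elienne sur $\Z$}, Invent. Math. \textbf{81} (1985), 515--538.

\bibitem{fvp04} J.~Fresnel and M.~van der Put, \emph{Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

\bibitem{sga1} A.~Grothendieck et al., \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

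\bibitem{sga7} A.~Grothendieck et al., \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem{har87} D.~Harbater, \emph{Galois coverings of the arithmetic line}, in Lecture Notes in Math. 1240, Springer, 1987, 165--195.

\bibitem{hub96} R.~Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Vieweg, 1996.

\bibitem{kp26} T.~Keller and C.~Pagano, \emph{Golod--Shafarevich for arithmetic surfaces}, arXiv:2610.06461.

\bibitem{mob89} L.~Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem. II}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 181--194.

\bibitem{mob01} L.~Moret-Bailly, \emph{Probl\`emes de Skolem sur les champs alg\'ebriques}, Compositio Math. \textbf{125} (2001), 1--30.

\bibitem{mum70} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem{ray90} M.~Raynaud, \emph{$p$-groupes et r\'eduction semi-stable des courbes}, in The Grothendieck Festschrift III, Birkh\"auser, 1990, 179--197.

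\bibitem{sai97} M.~Sa\"{\i}di, \emph{Rev\^etements mod\'er\'es et groupe fondamental de graphe de groupes}, Compositio Math. \textbf{107} (1997), 319--338.

\bibitem{sch03} R.~Schoof, \emph{Abelian varieties over cyclotomic fields with good reduction everywhere}, Math. Ann. \textbf{325} (2003), 413--448.

\bibitem{ser65} J.-P.~Serre, \emph{Zeta and $L$ functions}, in Arithmetical Algebraic Geometry, Harper \& Row, 1965, 82--92.

\bibitem{ser89} J.-P.~Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem{ser97} J.-P.~Serre, \emph{Galois cohomology}, Springer, 1997.

\end{thebibliography}

\end{document}
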